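# The Aronsson equation for arbitrary $C^1$ vector fields: absolute minimality and uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Let $X=(X_1,\dots,X_m)$ be $C^1$ vector fields on a domain of $\mathbb R^n$, subject to no rank or bracket condition. Let $f(x,p)$ be $C^1$, coercive and quasiconvex in $p$, with no critical points in $p$ other than minima. Theorem A shows that the continuous viscosity solutions of the Aronsson equation are exactly the absolute minimizers of $\operatorname{ess\,sup}f(x,Xu)$. When $f\ge0$ vanishes exactly at $p=0$, theorem C shows that the comparison principle holds on a bounded domain if and only if the domain contains no nonempty compact set invariant under the vector fields. In particular, the Dirichlet problem is uniquely solvable for every Hörmander system and all continuous boundary data.*

## §1. Introduction

Aronsson [A] introduced absolutely minimizing Lipschitz extensions (AMLE). Jensen [J] identified them with the viscosity solutions of the $\infty$-Laplace equation and proved their uniqueness. For a general Hamiltonian $H(x,Du)$ on $\mathbb R^n$, absolute minimizers solve the Aronsson equation by [BJW], and $C^1$ regularity of $H$ suffices for this by [CWY]. Yu [Y] proved the converse for convex, coercive $H\in C^2$, and Morfe [Mo] proved it when $H$ is an arbitrary norm independent of $x$. For uniqueness with convex Hamiltonians, see [JWY], [ACJS] and [MWZ].

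For vector fields satisfying Hörmander's condition, Wang [W] derived the Aronsson equation for homogeneous quasiconvex integrands. This was extended in [WY] and [PVW]. The paper [W] also proves uniqueness of viscosity solutions when the fields generate a Carnot group and the integrand is convex, homogeneous and independent of $x$. It suggests that uniqueness may hold for all Hörmander systems.

AMLE are unique in every length space [PSSW], but this does not give uniqueness for the equation. For the subelliptic $\infty$-Laplacian, that was proved in the Heisenberg, Grushin and Martinet settings in [B1], [B2] and [BB]. The closest work is a recent preprint of Memana [Me], which follows the Carnot group argument of [MM]. It states a comparison principle for continuous sub- and supersolutions of quasilinear equations built from smooth Hörmander fields. The coefficients there depend only on $Xu$ and obey a scaling condition, and the $\infty$-Laplacian is among the examples. We use nothing from [Me].

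Here we dispense with Hörmander's condition, with homogeneity, and with independence of $x$. We assume only the regularity needed to write down the equation.

Let $\Omega\subset\mathbb R^n$ be open, let $X_1,\dots,X_m\in C^1(\Omega,\mathbb R^n)$, and write $Xu=(X_1u,\dots,X_mu)$. The hypotheses on the integrand are:

**(f1)** $f\in C^1(\Omega\times\mathbb R^m)$ is quasiconvex in $p$, and $f(x,p)\to\infty$ as $|p|\to\infty$, locally uniformly in $x$.

**(f2)** $f_p(x,p)=0$ only if $p$ minimizes $f(x,\cdot)$.

**(f3)** $f(x,0)=0<f(x,p)$ for $p\ne0$.

Condition (f2) is automatic if $f$ is convex in $p$. The integrands in the uniqueness theorem of [W] satisfy all three conditions.

**Definition 1.1.** A *horizontal curve* is a Lipschitz curve $\gamma:[0,T]\to\Omega$, together with a control $a\in L^\infty([0,T],\mathbb R^m)$, such that $\gamma'=\sum_i a_iX_i(\gamma)$ a.e. A set $K\subset\Omega$ is *invariant* if it contains every horizontal curve that meets it.

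**Definition 1.2.** Put $F(v,V)=\operatorname{ess\,sup}_{V}f(x,Xv)$, with $Xv$ taken in the sense of distributions. A function $u\in C(\Omega)$ with $Xu\in L^\infty_{\rm loc}$ is an *absolute minimizer* if $F(u,V)\le F(v,V)$ whenever $V\subset\subset\Omega$ is open, $v\in C(\bar V)$, $Xv\in L^\infty(V)$ and $v=u$ on $\partial V$. For $f=|p|^2$ we call $u$ an AMLE.

The Aronsson equation is
$$-\mathcal A[u]:=-\sum_{i=1}^mX_i\big(f(x,Xu)\big)f_{p_i}(x,Xu)=0\quad\text{in }\Omega.\tag{1.1}$$

**Definition 1.3.** An upper semicontinuous $u:\Omega\to\mathbb R$ is a *subsolution* of (1.1) if $\mathcal A[\phi](x)\ge0$ whenever $\phi\in C^2$ and $u-\phi$ has a local maximum at $x$. A lower semicontinuous $v:\Omega\to\mathbb R$ is a *supersolution* if $\mathcal A[\phi](x)\le0$ whenever $v-\phi$ has a local minimum at $x$. A *viscosity solution* is both.

**Theorem A.** *Assume (f1) and (f2). A function $u\in C(\Omega)$ is a viscosity solution of (1.1) if and only if it is an absolute minimizer.*

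The main point is that solutions are minimizers. Even for $X_i=\partial/\partial x_i$, this weakens the $C^2$ hypothesis of [Y] to $C^1$. Taking $f=|p|^2$ gives

**Corollary B.** *For any $C^1$ vector fields, the AMLE are exactly the viscosity solutions of $-\sum_{i,j}X_iu\,X_ju\,X_iX_ju=0$.*

Our second theorem determines when comparison holds.

**Theorem C.** *Assume (f1)–(f3).*

*(1) Let $u$ be a subsolution and $v$ a supersolution of (1.1). If the set where $u-v$ attains its maximum over $\Omega$ is nonempty and compact, then it is invariant.*

*(2) For bounded $\Omega$, the following are equivalent:*

*(a) every subsolution $u$ and supersolution $v$ with $\limsup_{x\to\partial\Omega}(u-v)\le0$ satisfy $u\le v$ in $\Omega$;*

*(b) $\Omega$ contains no nonempty compact invariant set.*

Suppose the fields are smooth and satisfy Hörmander's condition. By the Chow–Rashevskii theorem (see [NSW]), the Carnot–Carathéodory distance is then finite and continuous on connected open sets. Invariant sets are therefore open, and (b) holds.

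**Corollary D.** *Let $X$ satisfy Hörmander's condition and let $f$ satisfy (f1)–(f3) on a domain $\Omega_0$. Let $\Omega\subset\subset\Omega_0$ be a domain and $g\in C(\partial\Omega)$. Then (1.1) has exactly one viscosity solution in $C(\bar\Omega)$ equal to $g$ on $\partial\Omega$. It is also the only absolute minimizer in $C(\bar\Omega)$ with these boundary values.*

The proofs rest on three ideas.

1. We compare a subsolution with cones, as in [CEG] and [CD]. Carnot–Carathéodory cones may be very irregular, so we relax the condition that curves start at the vertex. This produces Euclidean Lipschitz barriers that solve a Hamilton–Jacobi equation exactly.
2. Since the data are only $C^1$, we double variables with a penalization adapted to the Hamiltonian. It is built from a logarithmic Laplace transform, a standard device of convex geometry (cf. [BE]).
3. In place of Jensen's auxiliary equations or the finite differences of [AS], we maximize $u-v$ plus a small multiple of the local slope. We then apply Gronwall's inequality along a curve of ascent.

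Neither (f2) nor (f3) can be omitted, as three examples with $X=d/dx$ show.

- For $f=p^2+\sin^2x$, both $0$ and $\sin x$ solve (1.1) on $(0,\pi)$ (see [Y]). So theorem C needs (f3).
- If $f(p)$ is constant for $1\le|p|\le2$, every $C^2$ function with $1\le u'\le2$ is a solution. So theorem C needs (f2).
- For $f=x+(p^2-1)^3$, the function $u=x$ is a solution. On $(0,1)$, the competitor $x+\epsilon x(1-x)$ has a smaller value of $F$ for small $\epsilon>0$. So theorem A needs (f2).

We do not treat the nondifferentiable norms of [Mo], or the dependence on $u$ allowed in [PVW].

In §2 we introduce the cone property. In §3 we construct the penalization, and in §4 we prove that subsolutions have the cone property. Curves of ascent are built in §5. Theorem A is proved in §6, and theorem C and corollary D in §7.

## §2. Horizontal curves and the cone property

Let $\sigma(x)$ be the matrix with rows $X_i(x)$, and put $H(x,\xi)=f(x,\sigma(x)\xi)$. For a symmetric matrix $M$ write $M[b]=b\cdot Mb$. Then
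$$\mathcal A[\phi]=D^2\phi[H_\xi]+H_x\cdot H_\xi,$$
with $H_x$ and $H_\xi$ evaluated at $(x,D\phi)$. In §§2–5 we assume (f1) and
$$f(x,0)\le0,\qquad f_p(x,p)\ne0\ \text{ whenever } f(x,p)>0.\tag{2.1}$$
Under (f2), this can be arranged on any relatively compact open subset by subtracting a constant from $f$.

For $k>0$ the set $\{p:f(x,p)\le k\}$ is compact and convex, with $0$ in its interior. Let $N(x,k,p)$ be its gauge and $L_k(x,a)$ its support function. If $f(x,p)=k$, then $f_p(x,p)$ is a nonzero outer normal to this set, so $p\cdot f_p(x,p)>0$. The implicit function theorem, applied to $f(x,p/N)=k$, shows that $N$ is $C^1$ for $p\ne0$ and that $\partial N/\partial k<0$.

Consequently $L_k(x,a)$ is locally Lipschitz in $(x,k)$. For $x$ in a compact set and $k\le l$ in a compact subinterval of $(0,\infty)$, there are $c,C>0$ with
$$c|a|\le L_k(x,a)\le C|a|,\qquad e^{c(l-k)}L_k\le L_l\le e^{C(l-k)}L_k.\tag{2.2}$$
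Moreover, $\min_{|a|=1}L_k(x,a)\to\infty$ as $k\to\infty$, locally uniformly in $x$.

The *$k$-length* of a horizontal curve is $\ell_k(\gamma)=\int_0^TL_k(\gamma,a)\,dt$. A curve with $\ell_k\le s$ can be parametrized on $[0,s]$ with $L_k(\gamma,a)\le1$. Such curves, if confined to a compact set, form a compact family under uniform convergence. Indeed, the controls converge weakly$^*$ along a subsequence, and $L_k$ is convex in $a$.

We will use a *reflection*. Put $\check f(x,p)=f(x,-p)$. Then $v$ is a supersolution (or an absolute minimizer) for $f$ exactly when $-v$ is a subsolution (or an absolute minimizer) for $\check f$. The length of a curve for $\check f$ is the length of its reversal for $f$.

For upper semicontinuous $u$ define
$$u_k(x,s)=\sup\{u(\gamma(T)):\ \gamma\text{ horizontal},\ \gamma(0)=x,\ \ell_k(\gamma)\le s\}.$$
Given a compact $Q\subset\Omega$, call $R>0$ *admissible* for $(Q,k)$ if all curves starting in $Q$ with $\ell_k\le2R$ stay in one compact subset of $\Omega$. Every sufficiently small $R$ is admissible. If $R$ is admissible, then on $Q\times[0,2R]$ the supremum is attained and $u_k$ is upper semicontinuous.

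**Definition 2.1.** The function $u$ has the *cone property* if, for all $x\in\Omega$, $k>0$, $R$ admissible for $(\{x\},k)$, and $0<s<R$,
$$u_k(x,s)\ge u(x)+s\quad\Longrightarrow\quad u_k(x,R)-R\ge u_k(x,s)-s.\tag{2.3}$$

The next lemma is standard; see [LZ] for Hörmander fields.

**Lemma 2.2.** *Let $V\subset\Omega$ be open, $v\in C(V)$ and $k>0$. The following are equivalent:*

*(i) $Xv\in L^\infty_{\rm loc}(V)$ and $f(x,Xv)\le k$ a.e.;*

*(ii) $v(\gamma(T))-v(\gamma(0))\le\ell_k(\gamma)$ for every horizontal curve in $V$.*

**Proof.** Assume (i), and let $\eta_\epsilon$ be a standard mollifier. Integrate by parts as in [W, Lemma 2.2]. This writes $X(v*\eta_\epsilon)(x)-(Xv)*\eta_\epsilon(x)$ as the integral of $v(y)-v(x)$ against a kernel that is supported in $|y-x|\le\epsilon$ and bounded in $L^1$. Hence
$$X(v*\eta_\epsilon)-(Xv)*\eta_\epsilon\to0\quad\text{locally uniformly.}\tag{2.4}$$
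It follows that $a\cdot X(v*\eta_\epsilon)\le L_k(x,a)+o(1)|a|$ locally uniformly. Integrating along $\gamma$ gives (ii).

Assume (ii), fix $a\in\mathbb R^m$, and let $\varphi_t$ be the flow of $a\cdot X$. As $t\downarrow0$, the quotients $(v\circ\varphi_t-v)/t$ are locally bounded and at most $L_k(\cdot,a)+o(1)$. They converge to $a\cdot Xv$ as distributions. Thus $Xv\in L^\infty_{\rm loc}$ and $a\cdot Xv\le L_k(x,a)$ a.e. A countable dense set of vectors $a$ gives (i). ∎

We also need curves whose level $k$ varies with time. Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, and $\kappa\in C^1(\mathbb R)$ with values in a compact subinterval of $(0,\infty)$. Put
$$h(y,t,\xi)=\chi(y)\,N\big(y,\kappa(t),\sigma(y)\xi\big),$$
extended by zero for $y\notin\Omega$. This function is convex and positively homogeneous in $\xi$. It is $C^1$ where it is positive, and $h^2$ is $C^1$ everywhere.

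Suppose $\chi=1$ near $x$ and $h(x,t,\xi)=1$. Then $H(x,\xi)=\kappa(t)$, and differentiating $f(x,p/N)=\kappa(t)$ gives $(H_x,H_\xi)=\lambda(h_x,h_\xi)$ with $\lambda=\xi\cdot H_\xi>0$. So at such a point
$$M[H_\xi]+H_x\cdot H_\xi=\lambda^2\big(M[h_\xi]+h_x\cdot h_\xi\big)\quad\text{for every }M.\tag{2.5}$$

A *trajectory* is a solution of $\gamma'=\chi(\gamma)\sigma(\gamma)^Ta$ with $L_{\kappa(t)}(\gamma,a)\le1$. Outside $\operatorname{supp}\chi$, trajectories are constant. Write $a=|\beta|\beta/L_{\kappa(t)}(\gamma,\beta)$ with $|\beta|\le1$. Trajectories then become the solutions of a control system
$$\gamma'=Y(\gamma,t,\beta(t)),$$
where $Y$ is bounded, continuous, and uniformly Lipschitz in $\gamma$. The set of velocities at $(y,t)$ is compact and convex, with support function $h(y,t,\cdot)$. Trajectories have the same compactness property as above.

The following lemma expresses the known link between optimal control and the Aronsson operator (cf. [S]). Here $D\phi$ is the gradient in $y$, and $D^2\phi$ is the Hessian in $(y,t)$.

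**Lemma 2.3.** *Let $\phi$ be $C^2$ near $(y,t)$, and put $E=\phi_t+h(\cdot,\cdot,D\phi)$. If $h(y,t,D\phi)>0$, put*
$$b=h_\xi,\qquad\Theta=D^2\phi[(b,1)]+h_x\cdot b+h_t,$$
*evaluated at $(y,t,D\phi(y,t))$.*

*(1) Let $\gamma$ be a trajectory on $[t-\epsilon,t]$ ending at $y$. Suppose that every continuation of $\gamma$ satisfies $\phi(\gamma(s),s)\le\phi(y,t)$ for $s$ near $t$. Then $E(y,t)=0$, and $\Theta\le0$ if $h>0$.*

*(2) Suppose that $E(y,t)=0$ and $h>0$. If some trajectory on $[t,t+\epsilon]$ starting at $y$ satisfies $\phi(\gamma(s),s)\ge\phi(y,t)$, then $\Theta\ge0$.*

**Proof.** (1) Continue $\gamma$ with a constant $\beta$ that maximizes $D\phi(y,t)\cdot Y(y,t,\beta)$. This gives $E(y,t)\le0$. For $s<t$ close to $t$,
$$0\le\int_s^t(\phi_t+D\phi\cdot\gamma')\,ds'\le\int_s^tE(\gamma(s'),s')\,ds'.\tag{2.6}$$
Hence $E(y,t)=0$.

Let $b'$ be a limit point of $(y-\gamma(s))/(t-s)$ as $s\uparrow t$. It is a velocity at $(y,t)$, and (2.6) gives $D\phi\cdot b'\ge-\phi_t=h$. If $h>0$, the support function is differentiable at $D\phi$, so $b'=b$. Now $\Theta$ is the derivative of $E$ in the direction $(b,1)$. Therefore
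$$E(\gamma(s),s)=(s-t)\Theta+o(|s-t|),$$
and (2.6) yields $\Theta\le0$.

(2) Inequality (2.6) now holds with the integrals taken over $[t,s]$, $s>t$. The same expansion follows, and it yields $\Theta\ge0$. ∎

## §3. The construction of a penalization

For $C^1$ data the direction $h_\xi$ is merely continuous, and the usual penalization $|x-y|^2/r$ produces uncontrolled errors. We replace it by one whose Hessian is small in the directions in which $h_\xi$ can vary.

**Proposition 3.1.** *Let $G\in C^1(\mathbb R^{n+1}\times\mathbb R^n)$. Suppose $G(z,\xi)$ is convex and positively homogeneous of degree two in $\xi$, with $0\le G\le C|\xi|^2$. Let $Z\subset\mathbb R^{n+1}$ be compact. For small $r>0$ there are smooth functions $\Lambda_r(z,q)$, convex in $q$, with the following properties.*

*(1) $c|q|^2-1\le\Lambda_r(z,q)\le\frac12|q|^2+1$, with $c>0$ independent of $r$.*

*(2) Let $r\to0$ along a sequence. Let $z\in Z$ and $q$ depend on $r$, with $q$ bounded. Then $\xi:=D_q\Lambda_r(z,q)$ and $D_z\Lambda_r(z,q)$ are bounded. If also $\zeta\in\mathbb R^{n+1}$ is bounded and*
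$$(z_i,\xi_i)=(z,\xi)+O(r),\qquad b_i=G_\xi(z_i,\xi_i)+O(r),\qquad i=1,2,$$
*then*
$$\limsup_{r\to0}\ r\,D^2\Lambda_r(z,q)\Big[\Big(\zeta,\frac{b_1-b_2}r\Big)\Big]\le0.\tag{3.1}$$

**Proof.** Let $I(z,\cdot)$ be the Legendre transform of the uniformly convex function $G(z,\xi)+\frac12|\xi|^2$. The maximizer in this transform is unique and depends continuously on the variables, so $I\in C^1$. Also $I(z,\theta)$ is convex and homogeneous of degree two in $\theta$, with $c|\theta|^2\le I\le\frac12|\theta|^2$. The $C^1$ function
$$J(z,\xi,\theta)=I(z,\theta)+G(z,\xi)+\tfrac12|\xi|^2-\xi\cdot\theta$$
is nonnegative, and it vanishes exactly when $\theta=G_\xi(z,\xi)+\xi$.

Let $Z_1$ be the closed unit neighborhood of $Z$. Let $\omega$ be a concave, strictly increasing modulus of continuity for $DI$ and $DG$ on $Z_1\times\bar B_1$. By homogeneity, a multiple of $\omega$ is a modulus for $DJ$ when $z\in Z_1$ and $(\xi,\theta)$ is bounded.

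Put $\tau=r\omega(r)$. Let $I^r$ be the mollification of $I$ in $z$ at scale $r$, with an even kernel. For $z\in Z$,
$$|I^r-I|\le\tau|\theta|^2,\qquad|I^r_z-I_z|\le\omega(r)|\theta|^2,\qquad|I^r_{zz}|\le C\frac{\omega(r)}r|\theta|^2.\tag{3.2}$$
Define
$$\Gamma(z,\xi)=\tau\log\int_{\mathbb R^n}\exp\Big(\frac{\xi\cdot\theta-I^r(z,\theta)}\tau\Big)d\theta,\qquad\Lambda_r(z,q)=\max_\xi\{\xi\cdot q-\Gamma(z,\xi)\}.$$
Comparison with Gaussian integrals gives $\frac12|\xi|^2-1\le\Gamma\le\frac1{4c}|\xi|^2+1$ for small $r$. This proves (1).

Let $\varrho$ be the probability density proportional to the integrand above. Write $\langle\cdot\rangle$ for the mean and $\operatorname{sd}$ for the standard deviation with respect to $\varrho$. The function $\Gamma$ is smooth, and
$$D_z\Gamma=-\langle I_z^r\rangle,\qquad D^2\Gamma[(\zeta,e)]=\tau^{-1}\operatorname{sd}(e\cdot\theta-\zeta\cdot I^r_z)^2-\langle I^r_{zz}[\zeta]\rangle.$$
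In particular $\Gamma_{\xi\xi}>0$, so $\Lambda_r$ is smooth. With $\Gamma$ evaluated at $(z,\xi)$, $\xi=D_q\Lambda_r(z,q)$, we have
$$D_z\Lambda_r=\langle I^r_z\rangle,\qquad D^2\Lambda_r[(\zeta,q')]=\max_{e\in\mathbb R^n}\{2e\cdot q'-D^2\Gamma[(\zeta,e)]\}.\tag{3.3}$$

We turn to (2). Convexity and (1) show that $\xi$ is bounded. It suffices to argue along subsequences on which $(z,\xi)\to(\bar z,\bar\xi)$.

The functions $\xi\cdot\theta-I^r(z,\theta)$ are bounded above by $C-\frac c2|\theta|^2$. They converge locally uniformly to $\bar\xi\cdot\theta-I(\bar z,\theta)$, which has a single maximum point $\bar\theta$. Since $\tau\to0$, it follows that $\langle g\rangle\to g(\bar\theta)$ for every continuous $g$ of polynomial growth. By (3.2) and homogeneity, $|I_z^r(z,\theta)-I_z(\bar z,\theta)|\le o(1)|\theta|^2$. Hence $D_z\Lambda_r$ is bounded, and
$$\operatorname{sd}(\zeta\cdot I^r_z)\to0,\qquad r\langle I^r_{zz}[\zeta]\rangle\to0.\tag{3.4}$$

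Put $\theta_i=b_i+\xi$. The point $(z,\xi,\theta_i)$ lies within $O(r)$ of the zero $(z_i,\xi_i,G_\xi(z_i,\xi_i)+\xi_i)$ of $J$. As $J\ge0$, its gradient vanishes at that zero. Therefore $J(z,\xi,\theta_i)\le Cr\omega(r)=C\tau$. The maximum points of $\varrho$ stay in a bounded set, so (3.2) gives
$$\varrho(\theta_i)\ge e^{-C}\max\varrho.$$
Since $\varrho$ is log-concave, $\varrho(\frac{\theta+\theta_i}2)\ge e^{-C/2}\varrho(\theta)$ for every $\theta$. Let $\theta_0=\langle\theta\rangle$. A change of variables and Jensen's inequality give
$$\operatorname{sd}(e\cdot\theta)^2=2^{-n}\int\Big(e\cdot\Big(\frac{\theta+\theta_i}2-\theta_0\Big)\Big)^2\varrho\Big(\frac{\theta+\theta_i}2\Big)d\theta\ \ge\ 2^{-n-2}e^{-C/2}\big(e\cdot(\theta_i-\theta_0)\big)^2.$$
Put $s(e)=\operatorname{sd}(e\cdot\theta-\zeta\cdot I_z^r)$. Since $b_1-b_2=\theta_1-\theta_2$, we obtain
$$|e\cdot(b_1-b_2)|\le C\operatorname{sd}(e\cdot\theta)\le Cs(e)+C\operatorname{sd}(\zeta\cdot I^r_z).$$
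By (3.3), the expression in (3.1) is at most
$$\max_{s\ge0}\Big(2Cs-\frac r\tau s^2\Big)+2C\operatorname{sd}(\zeta\cdot I^r_z)+r\langle I^r_{zz}[\zeta]\rangle.$$
The first term equals $C^2\omega(r)$, and the other two tend to zero by (3.4). ∎

## §4. Comparison between subsolutions and cones

**Proposition 4.1.** *Every subsolution of (1.1) has the cone property.*

**Proof.** Let $x_0,k,s,R$ be as in definition 2.1, with $u_k(x_0,s)\ge u(x_0)+s$. Let $Q\subset\Omega$ be a compact set whose interior contains a compact set in which all curves from $x_0$ with $\ell_k\le2R$ lie. Choose $\chi=1$ near $Q$ and, for small $\delta>0$,
$$\kappa(t)=k-\delta(2+\tanh t).$$
By (2.2), a trajectory on $[0,R]$ starting at $x_0$ has $\ell_k\le e^{3C\delta}R\le2R$. Set
$$A=\max\{u(\gamma(t))-t:\ \gamma\text{ a trajectory},\ \gamma(0)=x_0,\ 0\le t\le R\}.$$
Again by (2.2), a curve realizing $u_k(x_0,s)$ can be run as a trajectory in time $e^{-c\delta}s$. Thus
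$$A>u_k(x_0,s)-s\ge u(x_0),$$
and $A$ is not attained with $t=0$.

We claim that $A$ is attained with $t=R$. This gives $u_k(x_0,e^{3C\delta}R)-R\ge u_k(x_0,s)-s$, and (2.3) follows as $\delta\to0$. Suppose the claim is false, so that $A$ is attained only with $0<t<R$.

*Step 1: a Lipschitz barrier.* For $j\ge1$ and $(y,t)\in\mathbb R^n\times[0,R]$, put
$$w(y,t)=\min\{j|\gamma(0)-x_0|:\ \gamma\text{ a trajectory on }[0,t],\ \gamma(t)=y\}.$$
Solving the control system backwards from different endpoints with the same $\beta$ shows that $w$ is Lipschitz in $y$, uniformly in $t$. Let $t<t'$ and let $\gamma$ be optimal for $(y,t')$. Since trajectories may rest,
$$w(\gamma(t),t)\le w(y,t')\le w(y,t).$$
So $w$ is Lipschitz in $t$ as well.

The maximum of $u(y)-w(y,t)-t$ on $Q\times[0,R]$ is at least $A$. As $u$ is bounded above on $Q$, the optimal trajectories for its maximum points start within $O(1/j)$ of $x_0$. By compactness and upper semicontinuity, these maximum points accumulate, as $j\to\infty$, only at points $(\gamma(t),t)$ that realize $A$. Fix $j$ so large that they all lie in $\operatorname{int}Q\times(0,R)$.

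*Step 2: doubling the variables.* Apply proposition 3.1 with $G=h^2/2$, $z=(y,t)$ and $Z=Q\times[0,R]$. Put
$$\Phi(x,y,t)=r\Lambda_r\Big(y,t,\frac{x-y}r\Big).$$
Let $(x,y,t)$ maximize $u(x)-w(y,t)-t-\Phi$ on $Q\times Q\times[0,R]$, and let $q=(x-y)/r$. Comparison with $(x,x,t)$ gives
$$c|q|^2-1\le\operatorname{Lip}(w)|q|+1.$$
So $q$ is bounded and $\Phi=O(r)$. Along a sequence $r\to0$ we therefore have $(x,y,t)\to(\bar x,\bar x,\bar t)$, where $(\bar x,\bar t)$ maximizes $u-w-t$. In particular $(x,y,t)$ is an interior point for small $r$.

Put $\xi_1=D_x\Phi=D_q\Lambda_r$ and $\xi_2=-D_y\Phi$. By proposition 3.1,
$$\xi_2=\xi_1+O(r),\qquad\Phi_t=O(r),$$
and we may assume $\xi_1\to\bar\xi$. Apply the theorem on sums [CIL, Theorem 3.2], with its parameter chosen small. It provides symmetric matrices $M_1,M_2$ such that
$$(\xi_1,M_1)\in\bar J^{2,+}u(x),\qquad\big((\xi_2,-1-\Phi_t),M_2\big)\in\bar J^{2,-}w(y,t),$$
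and, for all $b\in\mathbb R^n$ and $\zeta\in\mathbb R^{n+1}$,
$$M_1[b]-M_2[\zeta]\le D^2\Phi[(b,\zeta)]+r|(b,\zeta)|^2.\tag{4.1}$$

*Step 3: the two inequalities.* Let $\gamma$ be optimal for $w(y',t')$, with $0<t'<R$. Every continuation of $\gamma$ satisfies $w(\gamma(s'),s')\le w(y',t')$ for all $s'\in[0,R]$. Hence lemma 2.3(1) applies to every $C^2$ function touching $w$ from below at $(y',t')$. Passing to limits of jets, we get
$$h(y,t,\xi_2)=1+\Phi_t=1+O(r)$$
and, with $b_2=h_\xi(y,t,\xi_2)$,
$$M_2[(b_2,1)]+h_x(y,t,\xi_2)\cdot b_2+h_t(y,t,\xi_2)\le0.\tag{4.2}$$

It follows that $h(x,t,\xi_1)=1+O(r)$ and $h(\bar x,\bar t,\bar\xi)=1$. Since $\kappa'<0$ and $\partial N/\partial k<0$, we have $h_t(\bar x,\bar t,\bar\xi)>0$. So there is $t_1=t+O(r)$ with $h(x,t_1,\xi_1)=1$. Put $b_1=h_\xi(x,t_1,\xi_1)$. As $u$ is a subsolution, (2.5) gives
$$M_1[b_1]+h_x(x,t_1,\xi_1)\cdot b_1\ge0.\tag{4.3}$$

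Because $G_\xi=hh_\xi$, the vectors $b_1,b_2$ satisfy the hypotheses of proposition 3.1(2), with $z_1=(x,t_1)$ and $z_2=(y,t)$. The terms involving $h_x$ in (4.2) and (4.3) have the same limit. Combining (4.1)–(4.3) with $\zeta=(b_2,1)$, we find
$$0<h_t(\bar x,\bar t,\bar\xi)\le\limsup_{r\to0}\ r\,D^2\Lambda_r\Big[\Big(\zeta,\frac{b_1-b_2}r\Big)\Big]\le0.$$
This contradiction proves the claim. ∎

## §5. Curves of ascent

Call a horizontal curve short if $\int|a|\,dt$ is small. Define the forward slope
$$S^+u(x)=\inf\{k>0:\ u(\gamma(T))-u(\gamma(0))\le\ell_k(\gamma)\text{ for all sufficiently short }\gamma\text{ starting at }x\}.$$
Define the backward slope $S^-u(x)$ in the same way, using curves that end at $x$. Thus $S^-v$ is the forward slope of $-v$ for $\check f$.

**Lemma 5.1.** *Let $u$ be bounded and have the cone property, and let $U\subset\subset\Omega$ be open. There is $k_1>0$ such that $S^+u\le k_1$ on $\bar U$, and $u(\gamma(T))-u(\gamma(0))\le\ell_{k_1}(\gamma)$ for every horizontal curve in $\bar U$. Along such a curve $u\circ\gamma$ is Lipschitz, and for a.e. $t$,*
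$$(u\circ\gamma)'(t)\le L_k(\gamma(t),a(t))\quad\text{for all }k>S^+u(\gamma(t)).\tag{5.1}$$
*If $v$ is bounded and $-v$ has the cone property for $\check f$, the same statements hold for $v$ with $S^-v$ in place of $S^+u$.*

**Proof.** Take $R>\operatorname{osc}u$. For large $k_1$, this $R$ is admissible for $(\bar U,k_1)$. For $x\in\bar U$ we have $u_{k_1}(x,R)-R<u(x)$. By (2.3), $u_{k_1}(x,s)<u(x)+s$ for $0<s<R$. This proves the slope bound and, after subdividing, the inequality along curves.

Applying that inequality to subarcs and their reversals shows that $u\circ\gamma$ is Lipschitz. Then (5.1) holds at each Lebesgue point of $a$ where $u\circ\gamma$ is differentiable. The last assertion follows by reflection. ∎

The next lemma adapts the familiar increasing slope construction for $\infty$-subharmonic functions; see [C].

**Lemma 5.2.** *Let $u$ have the cone property, let $U\subset\subset\Omega$ be open, $x\in U$ and $k>0$. Suppose that $u_k(x,s)\ge u(x)+s$ for arbitrarily small $s>0$, as is the case when $k<S^+u(x)$. Then there is a horizontal curve $\gamma:[0,T]\to\bar U$ with*
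$$\gamma(0)=x,\qquad\gamma(T)\in\partial U,\qquad L_k(\gamma,a)\le1,\qquad u(\gamma(t))\ge u(x)+t\quad(0\le t\le T).$$

**Proof.** Let $Q\subset\Omega$ be a compact neighborhood of $\bar U$, and let $R$ be admissible for $(Q,k)$. Call $y\in Q$ *steep* if $u_k(y,s)\ge u(y)+s$ for all $s\in(0,R]$. By (2.3), $x$ is steep.

Take $r<R/2$ so small that curves from $\bar U$ with $\ell_k\le r$ stay in $Q$. Let $y\in\bar U$ be steep, and put $\alpha=u_k(y,r)$. For $0<s<r$, (2.3) gives $u_k(y,r+s)\ge\alpha+s$. A curve realizing $u_k(y,r+s)$ therefore has $k$-length greater than $r$. Let $y_s$ be its point at $k$-length $r$. Then
$$u(y_s)\le\alpha,\qquad u_k(y_s,s)\ge\alpha+s.$$
Applying (2.3) at $y_s$ gives $u_k(y_s,s')\ge\alpha+s'$ for $s<s'\le R$.

Let $y'$ be a limit point of $y_s$ as $s\to0$. It is reached from $y$ by a curve with $\ell_k\le r$, so $u(y')\le\alpha$. By upper semicontinuity, $u_k(y',s')\ge\alpha+s'$ for all $s'\in(0,R]$. Letting $s'\to0$, we conclude that $u(y')=\alpha\ge u(y)+r$ and that $y'$ is steep.

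Iterating from $x$ produces a curve $\gamma_r$ with $L_k\le1$ and $u(\gamma_r(ir))\ge u(x)+ir$ for $i=0,1,\dots$. It first meets $\partial U$ at a time at most $\sup_Uu-u(x)+r$, and we stop it there. By compactness and the upper semicontinuity of $u$, a limit of these curves as $r\to0$ has the required properties. ∎

## §6. Proof of theorem A

For $\psi\in C^2$ put $f^\psi(x,p)=f(x,p+X\psi(x))$. This integrand again satisfies (f1) and (f2). A function $u$ is a solution, or an absolute minimizer, for $f$ exactly when $u-\psi$ is one for $f^\psi$.

**Solutions are absolute minimizers.** Let $u$ be a viscosity solution. Arrange (2.1) locally by subtracting a constant. Proposition 4.1 and lemmas 5.1 and 2.2 then show that $Xu\in L^\infty_{\rm loc}$.

Let $V$ and $v$ be as in definition 1.2. We may subtract from $f$ any constant larger than $F(v,V)$. It therefore suffices to assume $F(v,V)<0$ and to prove $F(u,V)\le k$ for every $k>0$.

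Given $\epsilon>0$, choose an open set $U\subset\subset V$ that contains all points of $V$ at distance at least $\epsilon$ from $\partial V$, and such that $|u-v|<\epsilon$ on $\partial U$. By (2.4), quasiconvexity and the continuity of $f$, a sufficiently fine mollification $\psi$ of $v$ satisfies
$$|u-\psi|<\epsilon\ \text{ on }\partial U,\qquad f(x,X\psi)\le0\ \text{ and }\ |X\psi|\le\|Xv\|_\infty+1\ \text{ near }\bar U.$$
Thus $f^\psi$ satisfies (2.1) near $\bar U$. We compute lengths and slopes with $f^\psi$, and put $\tilde u=u-\psi$. Since $f^\psi(x,p)\le C|p|$ for $|p|\le1$, we have $L_k(x,a)\ge c_k|a|$ with $c_k>0$ independent of $\epsilon$.

Suppose that $S^+\tilde u(x)$ and $S^-\tilde u(x)$ both exceed $k$ at some $x\in U$. Proposition 4.1, lemma 5.2 and reflection give two curves from $x$ to $\partial U$, whose durations $T,T'$ satisfy
$$\tilde u(x)+T\le\epsilon,\qquad-\tilde u(x)+T'\le\epsilon.$$
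Hence $T+T'\le2\epsilon$, and $\operatorname{dist}(x,\partial U)\le C_k\epsilon$ with $C_k$ independent of $\epsilon$.

On $U'=\{x\in U:\operatorname{dist}(x,\partial U)>C_k\epsilon\}$ we therefore have $\min(S^+\tilde u,S^-\tilde u)\le k$. By both parts of lemma 5.1, $(\tilde u\circ\gamma)'\le L_k(\gamma,a)$ a.e. along every horizontal curve in $U'$. Lemma 2.2 gives
$$f(x,Xu)=f^\psi(x,X\tilde u)\le k\quad\text{a.e. in }U'.$$
The sets $U'$ exhaust $V$ as $\epsilon\to0$, so $F(u,V)\le k$.

For the other implication we need

**Lemma 6.1.** *Under (f1) and (2.1), every absolute minimizer has the cone property.*

**Proof.** Suppose that (2.3) fails for $x_0,k,s,R$. Let $y_1$ be the endpoint of a curve realizing $u_k(x_0,s)$. Choose $\chi$ as in §4, and take $\kappa\equiv l<k$. If $l$ is close to $k$, there is $\alpha$ with
$$\max\big\{u(x_0),\ u_k(x_0,e^{C(k-l)}R)-R\big\}<\alpha<u(y_1)-e^{-c(k-l)}s.$$
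Define
$$W(y)=\min\{j|\gamma(0)-x_0|+t:\ t\ge0,\ \gamma\text{ a trajectory on }[0,t],\ \gamma(t)=y\}.$$
As in §4, $W$ is locally Lipschitz. It is nonnegative, and $W(y_1)\le e^{-c(k-l)}s$. Along a curve in $\{\chi=1\}$ it increases by at most $\ell_l$.

As $j\to\infty$, the compact sets $\{W\le R\}$ decrease to the set of points reached from $x_0$ by trajectories in time at most $R$. So for large $j$ the set $\{W\le R\}$ lies in the interior of $\{\chi=1\}$, and $u-R<\alpha$ on it. For large $j$ we also have $u<\alpha$ on $\bar B_{R/j}(x_0)$.

The open set $V=\{W<R,\ u-W>\alpha\}$ then contains $y_1$, and $u=W+\alpha$ on $\partial V$. By minimality and lemma 2.2,
$$F(u,V)\le F(W+\alpha,V)\le l.$$
An optimal trajectory for $W(y_1)$ starts in $\bar B_{R/j}(x_0)$, hence outside $V$. Let $y_2\in\partial V$ be its last point outside $V$, and let $t'$ be the time remaining from there. Lemma 2.2 and the definition of $W$ give
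$$u(y_1)-u(y_2)\le t'\le W(y_1)-W(y_2).$$
Thus $u(y_1)-W(y_1)\le\alpha$, which contradicts $y_1\in V$. ∎

**Absolute minimizers are solutions.** By reflection it suffices to prove the subsolution inequality. Let $u-\phi$ have a local maximum at $x$. If $H_\xi(x,D\phi(x))=0$, there is nothing to prove. Otherwise there is a linear $\psi$ with $H(x,D\psi)<H(x,D\phi(x))$. After passing to $f^\psi$, subtracting a constant and shrinking $\Omega$, we may assume that (2.1) holds and that $k:=f(x,X\phi(x))>0$.

Let $k/2<l<k$, and choose $a$ with $a\cdot X\phi(x)>L_l(x,a)$. Let $\gamma$ be the curve with constant control $a$ that reaches $x$ at time $0$. Put $s_t=\ell_l(\gamma|_{[-t,0]})$. For small $t>0$,
$$u(x)-u(\gamma(-t))\ge\phi(x)-\phi(\gamma(-t))\ge s_t.$$
Fix a small $R$, independent of $l$ and $t$. For $t$ small, lemma 6.1 gives $u_l(\gamma(-t),R)-R\ge u(x)-s_t$. Letting $t\to0$ and then $l\uparrow k$, we obtain $u_k(x,R)\ge u(x)+R$.

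Lemma 5.2 now gives a curve $\tilde\gamma$ from $x$ with $L_k\le1$ and $\phi(\tilde\gamma(t))-t\ge\phi(x)$ for small $t$. Apply lemma 2.3(2) to $\phi(y)-t$, with $\kappa\equiv k$ and $\chi=1$ near $x$. Together with (2.5), it yields $\mathcal A[\phi](x)\ge0$. This completes the proof of theorem A. ∎

## §7. Proof of theorem C

Note that (f2) and (f3) imply (2.1).

**Proof of (1).** Let $\mu=\max_\Omega(u-v)$, and let $\Sigma$ be the compact set where it is attained. Choose open sets with $\Sigma\subset U\subset\subset\Omega'\subset\subset\Omega$.

For large $B$, replace $u$ by the subsolution $\max(u,-B)$ and $v$ by the supersolution $\min(v,B)$. Their difference is
$$\max(u-v,\ u-B,\ -B-v,\ -2B),$$
so on $\Omega'$ neither $\mu$ nor $\Sigma$ changes. We may thus assume that $u$ and $v$ are bounded.

Put $S=\max(S^+u,S^-v)$. By proposition 4.1 and lemma 5.1, $S\le k_1$ on $\bar U$ for some $k_1$. Along every horizontal curve in $\bar U$, for a.e. $t$,
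$$\max\{(u\circ\gamma)',(v\circ\gamma)'\}\le L_k(\gamma,a)\quad\text{for all }k>S(\gamma(t)).\tag{7.1}$$
For $k\ge0$ let
$$\nu(k)=\max\{|p|:\ f(x,p)\le k\text{ for some }x\in\bar U\},\qquad\psi(k)=k+\nu(k).$$
The function $\nu$ is continuous and nondecreasing, and $\nu(0)=0$ by (f3).

Choose $\eta>0$ with $u-v\le\mu-\eta$ on $\partial U$, and then $\epsilon>0$ with $\epsilon\psi(k_1)<\eta$. Consider
$$\Psi=u-v+\epsilon\psi(S)\quad\text{on }\bar U.$$
Take $x_j\in\bar U$ with $\Psi(x_j)\to\sup\Psi$ and $S(x_j)\to k_*$. Since $\sup\Psi\ge\mu$,
$$(u-v)(x_j)\to\mu_*:=\sup\Psi-\epsilon\psi(k_*)>\mu-\eta.$$
So $x_j\in U$ for large $j$. Put $\mathcal D=(\mu_*-(u-v))^+$. Then $\mathcal D(x_j)\to0$, while $\mathcal D\ge\mu_*-\mu+\eta>0$ on $\partial U$. The inequality $\Psi\le\sup\Psi$ gives
$$\epsilon\big(\psi(S)-\psi(k_*)\big)\le\mathcal D\quad\text{on }\bar U.\tag{7.2}$$

We claim that $k_*=0$. Suppose that $k_*>0$. After passing to a subsequence and, if necessary, replacing $(u,v,f)$ by $(-v,-u,\check f)$, we may assume that $S^+u(x_j)\to k_*$. Choose levels $k^{(j)}<\min(k_*,S^+u(x_j))$ tending to $k_*$.

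Lemma 5.2 gives curves $\gamma_j:[0,T_j]\to\bar U$ from $x_j$ to $\partial U$ with
$$L_{k^{(j)}}\le1,\qquad u(\gamma_j(t))\ge u(x_j)+t,\qquad T_j\le\operatorname{osc}u.$$
By (7.1), (2.2) and (7.2), for a.e. $t$,
$$(v\circ\gamma_j)'\le1+C\big(S(\gamma_j)-k^{(j)}\big)^+\le1+C(k_*-k^{(j)})+\frac C\epsilon\mathcal D(\gamma_j),$$
with $C$ independent of $j$. Integrating, and subtracting the lower bound for $u$, we obtain
$$\mathcal D(\gamma_j(t))\le\mathcal D(x_j)+C(k_*-k^{(j)})T_j+\frac C\epsilon\int_0^t\mathcal D(\gamma_j(s))\,ds.$$
Gronwall's inequality yields $\mathcal D(\gamma_j(T_j))\to0$. This contradicts the positive lower bound for $\mathcal D$ on $\partial U$, and proves the claim.

Since $k_*=0$, we have $\mu_*=\sup\Psi\ge\mu$. Hence $\mu_*=\mu$ and $\mathcal D=\mu-(u-v)$. By (7.2), $\nu(S)\le\mathcal D/\epsilon$. Applying (7.1) to a horizontal curve in $\bar U$ and to its reversal gives
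$$|(\mathcal D\circ\gamma)'|\le2\nu(S(\gamma))|a|\le\frac2\epsilon|a|\,\mathcal D(\gamma)\quad\text{a.e.}$$
By Gronwall's inequality, a curve that meets $\Sigma=\{\mathcal D=0\}$ stays in $\Sigma$ as long as it stays in $\bar U$. Since $\Sigma$ is a compact subset of $U$, the curve never leaves $\Sigma$. Thus $\Sigma$ is invariant.

**Proof of (2).** If (a) fails, then $u-v$ attains a positive maximum on a nonempty compact subset of $\Omega$. By (1) this set is invariant, so (b) fails.

Conversely, let $K$ be a nonempty compact invariant set. Let $u$ be its indicator function, and let $v=0$. Suppose that $u-\phi$ has a local maximum at $x$. If $x\notin K$, then $D\phi(x)=0$. If $x\in K$, then $\phi\ge\phi(x)$ on $K$ near $x$. As $K$ contains the integral curve of each $X_i$ through $x$, we get $X\phi(x)=0$.

Since $f_p(x,0)=0$, we have $\mathcal A[\phi](x)=0$ in both cases. So $u$ is a subsolution, $v$ is a solution, and (a) fails. This completes the proof of theorem C. ∎

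**Proof of corollary D.** Uniqueness follows from theorem C, and the assertion about absolute minimizers from theorem A. For existence we use Perron's method [CIL, §4]. The operator is continuous and degenerate elliptic, and comparison holds. It therefore suffices to construct upper and lower barriers at each $x_0\in\partial\Omega$.

Take $\chi\in C_c^\infty(\Omega_0)$ equal to $1$ on a connected neighborhood of $\bar\Omega$, and take $\kappa\equiv k$. Let $d(y)$ be the least time in which a trajectory goes from $x_0$ to $y$. By the Chow–Rashevskii theorem, $d$ is finite and continuous on $\bar\Omega$.

Suppose that $\phi$ touches $d$ from below at $y\in\Omega$. Lemma 2.3(1) applies to $\phi(\cdot)-t$ at $(y,d(y))$ along a time-optimal trajectory. It gives $h=1$ there and, by (2.5), $\mathcal A[\phi](y)\le0$. Thus $d$ is a supersolution in $\Omega$.

The maximal speed of trajectories tends to zero as $k\to\infty$. Hence $d(y)\ge\lambda_k|y-x_0|$ with $\lambda_k\to\infty$. Given $\epsilon>0$, the supersolution $g(x_0)+\epsilon+d$ therefore dominates $g$ on $\partial\Omega$ when $k$ is large, and it equals $g(x_0)+\epsilon$ at $x_0$. Lower barriers are obtained by reflection. ∎

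## References

[A] G. Aronsson, *Extension of functions satisfying Lipschitz conditions*. Ark. Mat. 6 (1967), 551–561.

[ACJS] S. Armstrong, M. Crandall, V. Julin, C. Smart, *Convexity criteria and uniqueness of absolutely minimizing functions*. Arch. Ration. Mech. Anal. 200 (2011).

[AS] S. Armstrong, C. Smart, *An easy proof of Jensen's theorem on the uniqueness of infinity harmonic functions*. Calc. Var. Partial Differential Equations 37 (2010).

[B1] T. Bieske, *On $\infty$-harmonic functions on the Heisenberg group*. Comm. Partial Differential Equations 27 (2002), 727–761.

[B2] T. Bieske, *Viscosity solutions on Grushin-type planes*. Illinois J. Math. 46 (2002), 893–911.

[BB] T. Bieske, F. Bowen, *Viscosity solutions in Martinet spaces*. arXiv:2601.19864.

[BE] S. Bubeck, R. Eldan, *The entropic barrier: exponential families, log-concave geometry, and self-concordance*. Math. Oper. Res. 44 (2019).

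[BJW] E. N. Barron, R. Jensen, C. Y. Wang, *The Euler equation and absolute minimizers of $L^\infty$ functionals*. Arch. Ration. Mech. Anal. 157 (2001), 255–283.

[C] M. Crandall, *A visit with the $\infty$-Laplace equation*. In Lecture Notes in Math. 1927, Springer, 2008.

[CD] T. Champion, L. De Pascale, *Principles of comparison with distance functions for absolute minimizers*. J. Convex Anal. 14 (2007).

[CEG] M. Crandall, L. C. Evans, R. Gariepy, *Optimal Lipschitz extensions and the infinity Laplacian*. Calc. Var. Partial Differential Equations 13 (2001), 123–139.

[CIL] M. Crandall, H. Ishii, P. L. Lions, *User's guide to viscosity solutions of second order partial differential equations*. Bull. Amer. Math. Soc. 27 (1992), 1–67.

[CWY] M. Crandall, C. Y. Wang, Y. Yu, *Derivation of the Aronsson equation for $C^1$ Hamiltonians*. Trans. Amer. Math. Soc. 361 (2009).

[J] R. Jensen, *Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient*. Arch. Rational Mech. Anal. 123 (1993), 51–74.

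[JWY] R. Jensen, C. Y. Wang, Y. Yu, *Uniqueness and nonuniqueness of viscosity solutions to Aronsson's equation*. Arch. Ration. Mech. Anal. 190 (2008).

[LZ] J. Liu, Y. Zhou, *A Rademacher type theorem for Hamiltonians $H(x,p)$ and application to absolute minimizers*. arXiv:2205.10503.

[Me] G. Neelakantan Memana, *Comparison theorems for weak solutions of nonlinear maximally sub-elliptic PDEs*. arXiv:2604.12291.

[MM] J. Manfredi, S. Mukherjee, *Comparison principles for degenerate sub-elliptic equations in non-divergence form*. Preprint, 2024.

[Mo] P. Morfe, *Comparison principles for the Finsler infinity Laplacian with applications to minimal Lipschitz extensions*. arXiv:2405.05684.

[MWZ] Q. Miao, C. Y. Wang, Y. Zhou, *Uniqueness of absolute minimizers for $L^\infty$-functionals involving Hamiltonians $H(x,p)$*. arXiv:1509.04371.

[NSW] A. Nagel, E. Stein, S. Wainger, *Balls and metrics defined by vector fields I*. Acta Math. 155 (1985), 103–147.

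[PSSW] Y. Peres, O. Schramm, S. Sheffield, D. Wilson, *Tug-of-war and the infinity Laplacian*. J. Amer. Math. Soc. 22 (2009).

[PVW] A. Pinamonti, S. Verzellesi, C. Y. Wang, *The Aronsson equation for absolute minimizers of supremal functionals in Carnot–Carathéodory spaces*. arXiv:2202.14008.

[S] P. Soravia, *On Aronsson equation and deterministic optimal control*. Appl. Math. Optim. 59 (2009).

[W] C. Y. Wang, *The Aronsson equation for absolute minimizers of $L^\infty$-functionals associated with vector fields satisfying Hörmander's condition*. Trans. Amer. Math. Soc. 359 (2007), 91–113; arXiv:math/0307198.

[WY] C. Y. Wang, Y. Yu, *Aronsson's equations on Carnot–Carathéodory spaces*. Illinois J. Math. 52 (2008).

[Y] Y. Yu, *$L^\infty$ variational problems and Aronsson equations*. Arch. Ration. Mech. Anal. 182 (2006).
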